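\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title[Nilpotent-by-abelian group actions]{Nilpotent-by-abelian group actions and hypersmooth equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Borel action of a locally compact Polish group with nilpotent commutator subgroup induces an essentially hyperfinite orbit equivalence relation. Neither freeness nor compact generation is assumed. This extends Cotton's theorem on locally compact abelian groups, and it answers Weiss's question for all countable metabelian groups and all countable amenable linear groups in characteristic zero. We also prove that Borel actions of increasing unions of locally compact Polish groups of polynomial growth are hypersmooth.
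\end{abstract}

\maketitle

\section{Introduction}

Borel reducibility measures how hard it is to tell the orbits of a group action apart. Two levels of this hierarchy concern us. A Borel equivalence relation is \emph{essentially hyperfinite} if it reduces to eventual agreement of binary sequences, and \emph{hypersmooth} if it reduces to eventual agreement of real sequences. One would like to know which algebraic properties of a group keep all of its actions at these levels.

For countable groups, Weiss \cite{W} asked whether amenability suffices for hyperfiniteness. The answer is positive for finitely generated groups of polynomial growth \cite{JKL}, for abelian groups \cite{GJ}, and for locally nilpotent groups \cite{SS}. Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST} added the polycyclic groups and the free actions of many solvable groups of finite asymptotic dimension. Recently Greb\'ik, Marks, Rozho\v{n} and Shinko \cite{GMRS} treated increasing unions of graphs of slow intermediate growth. They note that \cite{CJMST} leaves open the non-free actions of the lamplighter group $\Z_2\wr\Z$, and they name $\Z\wr\Z$ as the next test problem.

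Less is known for uncountable groups. Jackson, Kechris and Louveau \cite{JKL} proved essential hyperfiniteness for compactly generated locally compact groups of polynomial growth. Cotton \cite{C}, answering a question of Ding and Gao \cite{DG}, proved it for all second countable locally compact abelian groups. He deduced this from a hypersmoothness theorem for sums of a countable abelian group with countably many lines and circles.

We extend both of Cotton's theorems. Write \emph{lcsc} for locally compact, second countable and Hausdorff. An lcsc group has \emph{polynomial growth} if, for each compact set $S$, the Haar measure of $S^r$ is bounded by a polynomial in $r$. All nilpotent lcsc groups have this property.

\begin{theorem}\label{unionthm}
Let $G$ be a standard Borel group which is the union of an increasing sequence of lcsc groups of polynomial growth, with continuous inclusions. Then every Borel action of $G$ on a standard Borel space induces a hypersmooth equivalence relation.
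\end{theorem}

Our main result allows exponential growth and infinite asymptotic dimension.

\begin{theorem}\label{mainthm}
Let $G$ be an lcsc group with a finite index subgroup whose commutator subgroup is nilpotent. Then every Borel action of $G$ on a standard Borel space induces an essentially hyperfinite equivalence relation.
\end{theorem}

The theorem covers every metabelian lcsc group, among them $\Z\wr\Z$, all wreath products of two countable abelian groups, and the affine group of any local field. It also has the following consequence.

\begin{corollary}\label{linear}
Every Borel action of a virtually solvable lcsc group which is linear over some field is essentially hyperfinite. If a countable linear group is finitely generated, or is linear in characteristic zero, then all of its Borel actions are hyperfinite if and only if it is amenable.
\end{corollary}

The idea of the proof can be seen in $\Z\wr\Z$. Call the base group horizontal and the quotient $\Z$ vertical. We first color the space with boundedly many colors, separating nearby heights across horizontal distances as long as we please. We then cut the orbits of a finitely generated horizontal subgroup into bounded pieces, along walls whose dimension at a prescribed large scale is bounded independently of that scale. The orbits which come close to these walls at infinitely many scales form a hyperfinite set. On the other orbits, the last scale at which a point is close to a wall is a slowly varying function of the point. Working at this variable scale, we find vertical markers by a local algorithm and finish with an orthogonal marker argument.

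Section \ref{weights} gives two criteria for hypersmoothness. Section \ref{geometry} describes the groups and their stabilizers, Section \ref{markers} contains the marker constructions, and Section \ref{patching} joins the constructions made at different scales. The main theorems are deduced in Section \ref{proofs}.

\section{Preliminaries}

\subsection{Equivalence Relations and Marker Sets}
We fix a Borel linear order on each standard Borel space, and ``least'' refers to it. Choices from finite sets and quantifiers over countable classes are Borel by the Luzin--Novikov theorem, which we use without comment.

Suppose that there are Borel maps $\pi_i$ with $\pi_i(x)\,E\,x$, and that $x\,E\,y$ implies $\pi_i(x)=\pi_i(y)$ for all large $i$. Then $x\mapsto(\pi_i(x))_i$ shows that $E$ is hypersmooth. We also use the following facts.
\begin{itemize}
\item A countable disjoint union of hypersmooth relations is hypersmooth \cite{C}.
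\item A hypersmooth countable Borel equivalence relation is hyperfinite \cite{DJK}.
\item A countable Borel equivalence relation containing a hyperfinite one with finite index is hyperfinite \cite{JKL}.
\end{itemize}

Let an lcsc group $G$ act on $X$ in a Borel way, and let $\mu$ be a right Haar measure. We may assume that the action is continuous \cite{BK}. We identify a compact set $C\subseteq G$ with the Borel relation $\{(x,y):y\in Cx\}$.

For every compact symmetric neighborhood $\Omega$ of the identity there is an \emph{$\Omega$-marker set}: a Borel set $Y$ with $\Omega Y=X$ and $Y\cap\Omega y=\{y\}$ for $y\in Y$. This is proved in \cite[\S5.1]{C}, following Kechris \cite{K} and Slutsky. If $\Theta$ is a compact neighborhood of the identity with $\Theta^{-1}\Theta\subseteq\Omega$, and $g_ix$ are distinct points of $Y$, then the sets $\Theta g_i$ are disjoint. Hence
\begin{equation}\label{pack}
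|Y\cap Cx|\le\mu(\Theta C)/\mu(\Theta)
\end{equation}
for compact $C$. The \emph{retraction} onto $Y$ sends $x$ to the least point of $Y\cap\Omega x$.

\subsection{Colorings and Local Algorithms}
A Borel graph of degree at most $\Delta$ has a Borel $(\Delta+1)$-coloring \cite{KST}. We need two results of Linial \cite{L}, which build on work of Erd\H{o}s--Frankl--F\"uredi and of Cole--Vishkin. Such tools were brought into descriptive combinatorics by Bernshteyn \cite{B}. Here $\log^*$ is the iterated logarithm, taken to be at least $1$.
\begin{itemize}
\item[(L1)] For $\Delta\ge1$ and $M\ge2$, a set of size $O(\Delta^2\log M)$ has subsets $F_1,\dots,F_M$, none of which is contained in a union of at most $\Delta$ others.
\item[(L2)] For each $c$ there is a rule which finds a maximal independent set in any finite graph of degree at most $c$ whose vertices have distinct labels in $\{1,\dots,M\}$. Whether a vertex is selected depends only on the labeled ball of radius $O_c(\log^*M)$ around it.
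\end{itemize}

The next lemma follows an argument of Kuhn, Moscibroda and Wattenhofer \cite{KMW}. A pseudometric space is \emph{$c$-doubling} if, for every $r>0$, a ball of radius $10r$ contains at most $c$ points at pairwise distances greater than $r$.

\begin{lemma}\label{local}
For each $c$ there is $c'$ with the following property. Let $\rho\ge1$. Consider finite, linearly ordered, $c$-doubling pseudometric spaces $\cA$, colored by $\{1,\dots,M\}$ so that points of the same color are at distance at most $1$. There is a rule selecting $\cM\subseteq\cA$ such that
\begin{itemize}
\item[(i)] distinct points of $\cM$ are at distance greater than $\rho$, and every point of $\cA$ is within $3\rho$ of $\cM$;
\item[(ii)] whether $z\in\cM$ depends only on the ordered, colored ball of radius $c'\rho\log^*M$ around $z$.
\end{itemize}
\end{lemma}
\begin{proof}
Keep only the least point of each color, and then only the least of each set of survivors at distance zero from each other. Now let $i$ decrease from a large value to $0$. At stage $i$, use (L2) to pass to a maximal independent set for the graph joining survivors at distance at most $2^{-i}\rho$. This graph has degree at most $c$. It has no edges for large $i$, so the starting value is irrelevant. Since $\sum_i2^{-i}\rho=2\rho$, both assertions follow.
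\end{proof}

\section{Two criteria for hypersmoothness}\label{weights}

Let $E$ be an equivalence relation on a standard Borel space $X$. A \emph{weight} is a Borel function $f:X^2\to[0,1]$ which vanishes off $E$. We use the following terms.
\begin{itemize}
\item $f$ has \emph{order} at most $q$ if each $f(x,\cdot)$ is positive at no more than $q$ points.
\item $f$ \emph{covers} a set if, for each $x$ in the set, $f(x,z)=1$ for some $z$.
\item $f$ is \emph{$(R,\epsilon)$-flat} if $|f(x,z)-f(y,z)|\le\epsilon$ for all $(x,y)\in R$ and all $z$.
\item For a group action, $f$ has \emph{range} in $C$ if $f(x,z)>0$ implies $z\in Cx$.
\end{itemize}

\subsection{Increasing Unions}
The first criterion is a form of the orthogonal marker argument of Gao and Jackson \cite{GJ}. It is close to \cite[Theorem 7.3]{CJMST} and \cite[Theorem C]{GMRS}. We need a version which requires no uniform diameter bounds and no local finiteness.

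\begin{proposition}\label{union}
Let $R_0\subseteq R_1\subseteq\cdots$ be reflexive symmetric relations whose union generates $E$. Let $f_n$ be a weight of order at most $q_n$ which covers $X$ and is $(R_n,\epsilon_n)$-flat, where $\epsilon_n=1/(3q_{n+1}+6)$. Suppose that $(x,z),(z,z')\in R_{n+1}$ whenever $(x,y)\in R_n$, $f_n(x,z)>0$ and $f_n(y,z')>0$. Then $E$ is hypersmooth.
\end{proposition}
\begin{proof}
For $n\le i$ we define Borel maps $\pi^i_n:X\to X$ and Borel sets $I^i_n$ such that
\begin{itemize}
\item[(a)] $\pi^i_n(x)=\pi^i_n(y)$ whenever $x\notin I^i_n$ and $(x,y)\in R_n$;
\item[(b)] for fixed $n$, each point lies in at most $q_n+1$ of the sets $I^i_n$.
\end{itemize}
The recursion is on $i$, and for fixed $i$ it goes down in $n$. Let $\pi^i_i$ be the identity and $I^i_i=X$. For $n<i$ put
\[
\tau^i_n(z)=\frac{\max\bigl(1,\,|\{j:n<j\le i,\ z\in I^j_{n+1}\}|\bigr)}{q_{n+1}+2}\in[3\epsilon_n,1).
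\]
Let $p^i_n(x)$ be the least $z$ with $f_n(x,z)>\tau^i_n(z)$, and set
\[
\pi^i_n=\pi^i_{n+1}\circ p^i_n,\qquad
I^i_n=\{x:\exists z\in I^i_{n+1}\ \ |f_n(x,z)-\tau^i_n(z)|\le\epsilon_n\}.
\]
A witness $z$ to $x\in I^i_n$ has $f_n(x,z)>0$. The numbers $\tau^i_n(z)$, for those $i$ with $z\in I^i_{n+1}$, are $3\epsilon_n$ apart. So each $z$ is a witness for at most one $i$, which gives (b).

For (a), suppose that $p^i_n(x)\ne p^i_n(y)$, and let $z$ be the smaller of these points. Exactly one of $f_n(x,z)$ and $f_n(y,z)$ exceeds $\tau^i_n(z)$. By flatness and $x\notin I^i_n$, we have $z\notin I^i_{n+1}$. The two points are $R_{n+1}$-related, so they have the same image under $\pi^i_{n+1}$.

By (a) and (b), on any finite subset of an $R_n$-component the map $\pi^i_n$ is constant for all large $i$. Given $x\,E\,y$, choose $n$ so that $x$ and $y$ lie in one $R_n$-component. As $i$ varies, their images under $p^i_{n-1}\circ\dots\circ p^i_0$ range over a finite subset of that component. Hence $\pi^i_0(x)=\pi^i_0(y)$ for all large $i$.
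\end{proof}

\subsection{Discarding a Hypersmooth Set}
Now let $E$ be induced by an lcsc group $G$. Let $B_0\subseteq B_1\subseteq\cdots$ be compact symmetric neighborhoods of the identity with $B_k^3\subseteq B_{k+1}$ and $\bigcup_kB_k=G$.

A Borel function $\psi$ with values in $\N$ is \emph{$R$-controlled} if, for every $k$, it is bounded on the set of $R$-neighbors of $\{\psi\le k\}$. It is \emph{controlled} if it is $C$-controlled for every compact $C\subseteq G$. The second criterion uses the pigeonhole argument which underlies the usual constructions of toasts.

\begin{proposition}\label{dichotomy}
For $k\ge1$ let $f_k$ be a weight of order at most $q$, with range in a compact set $J_k\ni1$, which is $(J_{k-1}\cdots J_1B_k,1/k)$-flat. Put $\phi(x)=\sup_{k,z}kf_k(x,z)$. Then $\{\phi=\infty\}$ is an invariant Borel set on which $E$ is hypersmooth, and $\lceil\phi\rceil$ is controlled on its complement.
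\end{proposition}
\begin{proof}
If $y\in B_kx$, then $\phi(y)\le\max(\phi(x)+1,k)$. This gives invariance and control.

For $t\le q$, let $g_{k,t}(x)$ be $k$ times the difference between the $t$-th and $(t+1)$-st largest values of $f_k(x,\cdot)$. It changes by at most $2$ along $B_k$. So $\{\phi=\infty\}$ is the union of the $q$ invariant sets $\{\sup_kg_{k,t}=\infty\}$, and we may work on one of them.

If $g_{k,t}(x)>0$, let $p_k(x)$ be the least of the $t$ points at which $f_k(x,\cdot)$ is largest. Otherwise let $p_k(x)=x$. Put $\pi_k=p_k\circ\dots\circ p_1$. Given $x\,E\,y$, choose $k$ with $y\in B_kx$ and $g_{k,t}(x)>2$. Then $p_k$ is constant on $J_{k-1}\cdots J_1B_kx$, a set containing $\pi_{k-1}(x)$ and $\pi_{k-1}(y)$. Thus $\pi_j(x)=\pi_j(y)$ for all $j\ge k$.
\end{proof}

\section{Groups with nilpotent commutator subgroup}\label{geometry}

In Sections \ref{geometry}--\ref{patching}, $G$ is an lcsc group acting on $X$, and $N=\overline{[G,G]}$ is nilpotent of class at most $\nu\ge1$. The modular function of $G$ is trivial on $N$, so $\mu$ is invariant under left translation by $N$.

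\subsection{Heights}
By the Gleason--Yamabe theorem \cite{MZ}, there are an open subgroup $G^*$ and a compact normal subgroup $W$ of $G^*$ such that $G^*/W$ is a connected Lie group. Let $U_r\subseteq G^*$ be the preimage of the closed $r$-ball about the identity for a left invariant Riemannian metric. These are compact symmetric neighborhoods of the identity, $U_rU_s=U_{r+s}$, and $\mu(U_r)$ is at least a constant times $r^{\dim G^*/W}$ for $r\le1$.

Call $B$ \emph{admissible} if it is a compact symmetric neighborhood of the identity and $WBW=B$. In that case $K=N\cap B$ is invariant under conjugation by $W$. By compactness there is $\eta\in(0,1]$ with
\begin{equation}\label{normalize}
uKu^{-1}\subseteq K^2\quad\text{for all }u\in U_\eta.
\end{equation}
Consequently, for each $r$ there is $\xi$ such that $uKu^{-1}\subseteq K^\xi$ for $u\in U_r$. Thus we can move $U_r$ past $K^s$ at the cost of multiplying $s$ by a constant.

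Let $h:G\to A=G/NW$ be the quotient map. The subgroup $A_0=h(G^*)$ is an open connected abelian Lie group. Write $A$ as an increasing union of subgroups $A_n\cong A_0\times\Lambda_n$ with $\Lambda_n$ discrete and finitely generated. Put $G_n=h^{-1}(A_n)$, an open normal subgroup of $G$.

Fix $n$; we usually omit it from the notation. Give $A_0$ an invariant flat metric, scaled so that $h(U_r)$ lies in the $r$-ball. Give $A_n$ the sum of this metric and $12$ times a word metric on $\Lambda_n$. For $g\in G_n$ let $|g|$ be the distance from $h(g)$ to $0$, and define
\[
d(x,y)=\inf\{|g|:g\in G_n,\ gx=y\}.
\]
This is a Borel pseudometric on each $G_n$-orbit, and it vanishes on $N$-orbits. Lifting points to $A_n$ shows that all $G_n$-orbits are $c_n$-doubling, for a constant $c_n$ depending only on $n$.

There are an integer $\kappa\ge1$ and an admissible set $V$ with $U_\kappa\subseteq V\subseteq G_n$ such that
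\begin{equation}\label{lift}
\{g:|g|\le11\}\subseteq U_\kappa N,\qquad \{g:|g|\le t\}\subseteq V^tN\quad(t=1,2,\dots).
\end{equation}
An admissible $B$ with $V\subseteq B\subseteq G_n$ is called \emph{ample}. When an ample $B$ is understood we write $K_w=N\cap B^w$. Note that
\begin{equation}\label{commute}
B^tK_w^s\subseteq K_{w+2t}^sB^t.
\end{equation}

\subsection{Packing}

\begin{lemma}\label{packing}
Let $K$ be a compact symmetric neighborhood of the identity in $N$. Suppose that $K^2\subseteq FK$ with $F\subseteq N$ finite, and let $a=\nu^2|F|^\nu$. Let $C\subseteq G$ be compact.
\begin{itemize}
\item[(i)] For every marker set $Y$ we have $|Y\cap CK^sx|=O(s^a)$, uniformly in $x$.
\item[(ii)] Suppose that $U=U_\eta$ satisfies \eqref{normalize} and that $U^3C$ is covered by $b$ right translates of $U$. For each integer $L\ge2$ there is $s\in[L,L^2]$ such that, with $\Omega=UK^{2s}U$, every $\Omega$-marker set has at most $25^{2a}b$ points in each set $\Omega K^{2L}Cx$.
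\end{itemize}
\end{lemma}
\begin{proof}
We have $K^s\subseteq F^{s-1}K$. By the Magnus embedding \cite{MKS}, the value of a positive word in a nilpotent group of class at most $\nu$ is determined by the number of times each word of length at most $\nu$ occurs in it as a subsequence. Hence $|F^{s-1}|\le s^a$. So $K^s$ is covered by $s^a$ left translates of $K$ by elements of $N$, and, by symmetry, by $s^a$ right translates. Now (i) follows from \eqref{pack}.

For (ii) put $v(s)=\mu(K^sU)\le s^av(1)$ and $j=\lceil\log_{25}L\rceil$. Then $v(25^jL)\le25^{2aj}v(L)$. So $v(25s)\le25^{2a}v(s)$ for some $s=25^iL$ with $i<j$, and this $s$ is at most $L^2$. Take $\Theta=K^sU$, so that $\Theta^{-1}\Theta=\Omega$. Since $UK^r\subseteq K^{2r}U$,
\[
\Theta\Omega K^{2L}C\subseteq K^{9s+16L}U^3C\subseteq K^{25s}U^3C.
\]
This set has measure at most $b\,v(25s)$, and \eqref{pack} applies.
\end{proof}

\subsection{Stabilizers}
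From now on the sets $B_m$ are admissible. Put
\[
D_{m,k}=B_m(N\cap B_m)^k,\qquad D^n_{m,k}=D_{m,k}\cap G_n.
\]
We think of $m$ as the rank of a move and of $k$ as its length. Normality of $N$ gives
\begin{equation}\label{products}
D_{m,k}^{-1}\subseteq D_{m+1,k},\qquad D_{m,k}^2\subseteq D_{m+1,2k}.
\end{equation}
In particular, the rank of a product does not depend on the lengths of the factors.

Let $G_x$ be the stabilizer of $x$. Let $X_{m,k}$ be the set of $x$ such that, for every integer $t\ge1$ and every $g\in G_x\cap G_n$ with $|g|<t$, there is $\gamma\in G_x\cap(D^n_{m,k})^t$ with $|g\gamma^{-1}|\le1$. This set is Borel, because for $\sigma$-compact $\Sigma\subseteq G_n$ the closure of $h(G_x\cap\Sigma)$ is a Borel function of $x$.

\begin{lemma}\label{stabilizers}
Every point lies in some $X_{m,0}$, and $D_{m,k}^{-1}X_{m,k}\subseteq X_{m+2,4k}$.
\end{lemma}
\begin{proof}
Let $P=h(G_x\cap G_n)$. Modulo a compact subgroup, $A_n$ is a closed subgroup of a Euclidean space. Choose a finite set $F_0\subseteq P$ whose image is a basis for the span of the image of $P$. An element of $P$ of norm less than $t$ differs from a sum of $O(t)$ elements of $\pm F_0$ by an element of a fixed bounded subset of $P$. This subset has a finite $1$-dense subset $F_1$. Lift $\pm F_0\cup F_1$ to a finite set $F\subseteq G_x\cap G_n$ containing $1$. Then $\gamma$ can always be found in $F^{jt}$, for a constant $j$, and it suffices to have $F^j\subseteq B_m$.

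The second assertion follows from \eqref{products}, since conjugation by $G$ preserves $G_n$ and $h$.
\end{proof}

The next lemma replaces freeness. It says that nearby points of similar height are joined by a short vertical move and a horizontal move of known rank.

\begin{lemma}\label{shorten}
Let $B\supseteq B_m\cap G_n$ be ample. There is an integer $\beta\ge1$ such that, for all integers $k,t\ge1$, all $x\in X_{m,k}$ and all $y,y'\in B^tx$:
\begin{itemize}
\item[(i)] if $d(y,y')\le r\le t$ with $r$ an integer, then $y'\in K_{\beta t}^{\beta tk}B^{r+2}y$;
\item[(ii)] if $d(y,y')<9$, then $y'\in K_{\beta t}^{\beta tk}U_\kappa y$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $y=bx$ and $y'=b'x=g_0y$, with $b,b'\in B^t$ and $|g_0|<d(y,y')+1$. The element $b^{-1}g_0^{-1}b'$ fixes $x$ and has norm $O(t)$. Approximate it by $\gamma\in G_x\cap(BK_1^k)^{O(t)}$ as in the definition of $X_{m,k}$. Then $g=b'\gamma^{-1}b^{-1}$ satisfies $gy=y'$ and $|g|<d(y,y')+2$.

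By \eqref{commute}, $g\in K_{O(t)}^{O(tk)}B^{O(t)}$. By \eqref{lift}, $g\in Ng_1$, where $g_1\in B^{r+2}$ in case (i) and $g_1\in U_\kappa$ in case (ii). Therefore $gg_1^{-1}\in K_{O(t)}^{O(tk)}(N\cap B^{O(t)})$, as required.
\end{proof}

\section{Marker constructions}\label{markers}

\subsection{Separating Heights with Few Colors}
Let $\exp_j$ be the $j$-fold iterated exponential. The number of colors in the next lemma does not depend on $L$, and this is its point.

\begin{lemma}\label{coloring}
Let $B$ be ample. For all sufficiently large $w$ and every $L\ge2$, there is a Borel coloring of $X$ with at most $\exp_3w$ colors in which $x$ and $y$ have different colors whenever $y\in K_w^LB^wK_w^Lx$ and $d(x,y)>1/w$.
\end{lemma}
\begin{proof}
Let $\Gamma(w,L)$ be the graph in the statement and $\chi(w,L)$ its Borel chromatic number. Implied constants are independent of $w$ and $L$. Choose an integer $\theta\ge2$ with $\mu(B^{j+1})\le\theta^j\mu(B)$ for all $j\geq1$. A subset of $B^j$ in which distinct elements satisfy $g'g^{-1}\notin B^2$ then has at most $\theta^j$ elements.

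The retraction onto a $U_{1/(2w)}$-marker set sends neighbors in $\Gamma(w,L)$ to distinct points which are related by $B^{(2L+1)w+2}$. By \eqref{pack}, this relation has degree $\exp(O(wL))$ on the marker set. Hence
\begin{equation}\label{crude}
\chi(w,L)\le\exp(O(wL)).
\end{equation}

We next compare $\Gamma(w,L)$ with $\Gamma(4w,12L^2)$, for $w\ge3$. Put $\eta=\theta^{-4w}$ and $U=U_\eta$. For $0\le i\le1/\eta$, consider the increasing sets
\[
K^{(i)}=N\cap U_{i\eta}B^{3w}U_{i\eta}\subseteq B^{3w+2}.
\]
If we could choose $g_i\in K^{(i+1)}\setminus K_2K^{(i)}$ for every $i<1/\eta$, we would have $g_ig_j^{-1}\notin B^2$ for $j<i$, contradicting the choice of $\theta$. So some $K=K^{(i)}$ has $K^{(i+1)}\subseteq K^2$. This $K$ satisfies \eqref{normalize} and $K_{3w}\subseteq K\subseteq K_{4w}$.

A maximal separated subset of $K_{8w}$ shows that $K^2\subseteq FK_2\subseteq FK$ for some $F\subseteq N$ with $|F|\le\theta^{8w}$. Similarly, $U^3B^w$ is covered by $\exp(O(w))$ right translates of $U$. Apply Lemma \ref{packing}(ii) with $C=B^w$. We get a retraction $\sigma$ onto an $\Omega$-marker set $Y'$ which has at most $\Delta=\exp_2(O(w))$ points in each set $\Omega K^{2L}B^wx$.

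If $y$ is a neighbor of $x$, then $y\in K^{2L}B^wx$ by \eqref{commute}. Moreover,
\[
\Omega K^{2L}B^w\Omega\subseteq K^{4s+8L}B^{w+4}K^{4s},\qquad
d(\sigma x,\sigma y)>\frac1w-4\eta\ge\frac1{4w}.
\]
So $\sigma$ is a homomorphism from $\Gamma(w,L)$ to $\Gamma(4w,12L^2)$.

Let $c$ be a Borel $M$-coloring of the latter graph, and take the sets $F_i$ from (L1). Color $x$ by the least element of $F_{c(\sigma x)}$ which lies in no $F_{c(z)}$ with $z\in Y'\cap\Omega K^{2L}B^wx$ and $c(z)\ne c(\sigma x)$. This is a proper Borel coloring of $\Gamma(w,L)$ with $\exp_2(O(w))\log M$ colors. For $w$ sufficiently large, independently of $L$, we conclude that
\[
\chi(4w,12L^2)\le\exp_3(4w)\quad\Longrightarrow\quad\chi(w,L)\le\exp_3w.
\]
After $j$ steps, $(w,L)$ becomes $(4^jw,(12L)^{2^j}/12)$. For large $j$, \eqref{crude} bounds the chromatic number at this pair by $\exp_3(4^jw)$. Downward induction on $j$ completes the proof.
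\end{proof}

\subsection{Walls of Bounded Dimension}
Fix a $U_1$-marker set $Y$ for the rest of Sections \ref{markers} and \ref{patching}. In this subsection, also fix an ample $B$ and a set $K=K_w$. Define
\[
P_k=\{v\in Y: uv\in U_\kappa K^kv\text{ whenever }u\in U_{6\kappa}\text{ and }d(uv,v)<9\}.
\]
It suffices to test a countable dense set of $u$, so $P_k$ is Borel. Choose $\xi$ with $uKu^{-1}\subseteq K^\xi$ for $u\in U_{6\kappa}$. The definition gives
\begin{equation}\label{strip}
v\in P_k\cap U_{6\kappa}K^sx\ \text{ and }\ d(v,x)<9\quad\Longrightarrow\quad v\in U_\kappa K^{s+\xi k}x.
\end{equation}
A \emph{$k$-path} is a sequence $v_0,\dots,v_r$ in $P_k$ with $v_{i+1}\in U_{2\kappa}KU_{2\kappa}v_i$ and $d(v_i,v_0)\le1$ for all $i$.

We block long $k$-paths with spheres of random radii. Random ball carving was used in the Borel setting by Bernshteyn and Yu \cite{BY}. The aim of a dimension bound independent of the scale is suggested by transfinite asymptotic dimension, as in \cite{ZW}.

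\begin{lemma}\label{walls}
There is $q$, depending only on $K$, with the following property. For every $k$, every compact $C\subseteq G$ and every $\epsilon>0$, there are a Borel set $Z\subseteq Y$, an integer $L\ge2$ and a weight $f$ on $X$ such that
\begin{itemize}
\item[(i)] $f$ has order at most $q$, has range in a compact set, is $(C,\epsilon)$-flat, and covers $CZ$;
\item[(ii)] every $k$-path $v_0,\dots,v_r$ avoiding $Z$ has $v_r\in U_\kappa K^Lv_0$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that $C$ is symmetric and contains $1$. Put $p=\lceil1/\epsilon\rceil$ and $C'=C^{2p}$. Let $a$ be as in Lemma \ref{packing} for $K$, let $\ell$ be a large integer, and set
\[
L=\ell^{2a+4},\qquad q=a(2a+4).
\]
Implied constants may depend on everything except $\ell$ and the points of $X$.

\emph{Step 1: small balls.} Join $v,v'\in P_k$ when $v'\in U_{2\kappa}KU_{2\kappa}v$. By \eqref{strip}, if a path in this graph has length at most $\ell$ and $d$-diameter at most $8$, then its endpoints are related by $U_\kappa K^{O(\ell)}$. Apply Lemma \ref{packing}(ii) to $K$ and $U_\kappa$, with a suitable multiple of $\ell$ in place of $L$. We get a retraction $\sigma_1:X\to Y_1$ which takes $O(1)$ values on each of these sets $U_\kappa K^{O(\ell)}x$. The points $x$ and $\sigma_1(x)$ are related, in both directions, by $U_2K^{O(\ell^2)}$.

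For $y\in Y_1$, restrict the graph to $\{v\in P_k:d(v,y)\le4\}$. Let $S_y(r)$ be the set of vertices whose distance in this subgraph from $\sigma_1^{-1}(y)$ is exactly $r$, and let $H_y=\bigcup_{r\le\ell}S_y(r)$. Each point lies in $O(1)$ of the sets $H_y$, and
\begin{equation}\label{ballsize}
H_y\subseteq U_{\kappa+2}K^{O(\ell^2)}y.
\end{equation}

\emph{Step 2: blocks.} For $v\in Y$, let $Q_v=Y\cap U_\kappa K^Lv$ be the \emph{box} at $v$. It has $O(L^a)=O(\ell^q)$ points. Say that $y\in Y_1$ \emph{affects} $Q_v$ if $H_y$ meets $C'Q_v$.

Put $C''=U_{\kappa+2}C'U_\kappa$. Choose $K'=N\cap B_{m'}$ containing all conjugates of $K$ by elements of $C''$. For large $\ell$, if $y$ affects $Q_v$ then $y\in(K')^{2L}C''v$. Let $\tau$ be the retraction given by Lemma \ref{packing}(ii) for $K'$, $C''$ and $L$.

The fibers of $\tau$ on $Y_1$ are finite sets, which we call \emph{blocks}. A block affects a box if one of its points does. Each box is affected by $O(1)$ blocks. By Lemma \ref{packing}(i) for $K'$, each block affects $\ell^{O(1)}$ boxes. So the blocks have a finite Borel coloring in which blocks affecting a common box have different colors.

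\emph{Step 3: the radii.} We treat the color classes in turn, and choose $r_y\in\{1,\dots,\ell\}$ for the points $y$ of each block. A block \emph{hits} $v\in Y$ if $C'v$ meets $S_y(r_y)$ for some $y$ in the block. The \emph{load} of $v$ is the number of blocks treated so far which hit it.

Consider a block about to be treated, a box $Q$ which it affects, and $j<q$. Let $Q^j$ be the set of points of $Q$ with current load $j$. Choose the radii of the block independently and uniformly. Let $\zeta_y$ be the number of $v\in Q^j$ for which $C'v$ meets $S_y(r_y)$. These variables are independent. By \eqref{ballsize} and Lemma \ref{packing}(i), they are bounded by some $M=O(\ell^{2a})$.

Each $C'v$ contains $O(1)$ points of $Y$. Each such point lies in $O(1)$ sets $H_y$, and lies in $S_y(r_y)$ with probability at most $1/\ell$. So the mean of $\zeta=\sum_y\zeta_y$ is $O(|Q^j|/\ell)$. Since $\mathbb{E}\exp(\zeta/M)\le\exp(2\mathbb{E}\zeta/M)$, Markov's inequality gives
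\[
\mathbb{P}\bigl(\zeta>2\mathbb{E}\zeta+\ell^{2a+1}\bigr)\le\exp(-\ell^{2a+1}/M)\le\exp(-\ell/O(1)).
\]
There are only $\ell^{O(1)}$ pairs $(Q,j)$. For large $\ell$, some choice of radii therefore avoids all of these events. We take the lexicographically least such choice.

When all blocks have been treated, let $n_j$ be the number of points of a given box with load at least $j$. Only $O(1)$ blocks affect the box, and they have different colors. Hence
\[
n_{j+1}\le O(n_j/\ell)+O(\ell^{2a+1})\qquad(j<q).
\]
As $n_0=O(\ell^q)$, we obtain $n_q=O(\ell^{2a+1})$. Let $Z$ be the set of points of $\bigcup_yS_y(r_y)$ whose load is less than $q$.

\emph{Step 4: proof of \textup{(i)}.} Label $v\in Z$ by $\tau(y)$, where $y$ is least with $v\in S_y(r_y)$. If $v\in Z$, then fewer than $q$ labels occur on $Z\cap C'v$, because each of them belongs to a block hitting $v$. Let $\delta(x,z)$ be the least $i$ such that $C^ix$ contains a point of $Z$ with label $z$, or $\infty$ if there is none. Then
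\[
f(x,z)=\min\bigl(1,\max(0,(p+1-\delta(x,z))/p)\bigr)
\]
satisfies (i).

\emph{Step 5: proof of \textup{(ii)}.} Erasing loops, we may assume that the points of the path are distinct. Let $i_0=0$. Given $i_j$, put $y=\sigma_1(v_{i_j})$. The whole path lies in the subgraph associated with $y$, and $v_{i_j}\in S_y(0)$. Let $i_{j+1}$ be the first index after $i_j$ at which the path meets $S_y(r_y)$, if there is one. Between these indices the path stays in $H_y$. If there is no such index, it stays in $H_y$ until its end.

By \eqref{ballsize}, \eqref{strip} and induction, this part of the path lies in $U_\kappa K^{O((j+1)\ell^2)}v_0$. The points $v_{i_1},v_{i_2},\dots$ lie on chosen spheres but not in $Z$, so they have load at least $q$. Let $n_q$ be the number of points of $Q_{v_0}$ with load at least $q$. For large $\ell$, the first $n_q+1$ parts of the path lie in $Q_{v_0}$, since $O((n_q+1)\ell^2)=O(\ell^{2a+3})\le L$. So $i_{n_q+1}$ cannot exist, and $v_r\in Q_{v_0}$.
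\end{proof}

Apply this lemma recursively for $k=1,2,\dots$, with $\epsilon=1/k$ and $C=J_{k-1}\cdots J_1B_k$, where $J_i\ni1$ is a compact set containing the range of the $i$-th weight. Proposition \ref{dichotomy} then gives the following.

\begin{corollary}\label{farwalls}
After removing an invariant Borel set on which $E$ is hypersmooth, there are a controlled function $\phi$, Borel sets $Z_k\subseteq Y$ and integers $L_k\ge2$ such that
\begin{itemize}
\item[(i)] $B_kx\cap Z_k=\emptyset$ whenever $k>\phi(x)$;
\item[(ii)] every $k$-path $v_0,\dots,v_r$ avoiding $Z_k$ has $v_r\in U_\kappa K^{L_k}v_0$.
\end{itemize}
\end{corollary}

For each $n$ and $m$, fix an ample $B\supseteq B_m\cap G_n$. We apply the corollary for all triples $(n,m,w)$ and remove the countably many exceptional sets. In the rest of Sections \ref{markers} and \ref{patching}, $X$ denotes what remains.

\subsection{Vertical Markers}

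\begin{lemma}\label{localweight}
For all $n$, $m$ and $\epsilon\in(0,1]$ there are $m'$ and a controlled function $\phi$ with the following property. For each $k\ge1$, put
\[
O=\{x\in Y\cap X_{m,k}:\phi(x)\le k\}.
\]
Then there are $k'$ and a weight $f$ on $Y$ which has order at most $c_n$, has range in $D^n_{m',k'}$, covers $O$, and is $(D^n_{m,k}\cap O^2,\epsilon)$-flat.
\end{lemma}
\begin{proof}
Let $B$ be the ample set fixed for $n$ and $m$. Let $\beta$ be given by Lemma \ref{shorten}, and let $c'$ be given by Lemma \ref{local} for $c=c_n$. Choose $\rho\ge1$ with $|b|\le\epsilon\rho$ on $B$. Choose an integer $T$ so large that, with $w=(\beta+2)(T+9)$ and $M=\lfloor\exp_3w\rfloor$, Lemma \ref{coloring} applies to $w$ and
\begin{equation}\label{room}
T\ge5\rho+c'\rho\log^*M.
\end{equation}
This is possible because $\log^*M=\log^*w+O(1)$. Let $K=K_w$, and take $\phi$ from Corollary \ref{farwalls}. None of these choices depends on $k$.

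Now fix $k$. Call $x,y\in O$ \emph{adjacent} if $y\in K_1^kBK_1^kx$. This relation is symmetric and contains $D^n_{m,k}\cap O^2$. Adjacent points satisfy $d(x,y)\le\epsilon\rho$.

\emph{Claim 1. There is $k_1$ such that, if $x,y$ are adjacent, $u\in B^{T+4}x$ and $d(u,y)\le T$, then there are points $u=u_0,\dots,u_r$ with $u_{i+1}\in Ku_i$, $u_r\in B^{T+2}y$ and $U_1u_i\subseteq K^{k_1}B^{T+3}y$.}

Indeed, \eqref{commute} gives $u\in K^{2k}B^{T+5}y$. Lemma \ref{shorten}(i), with base point $y$ and $t=T+5$, then gives $u\in K^rB^{T+2}y$ for $r=2k+\beta tk$. We may take $k_1=\xi r$.

\emph{Claim 2. There is $j$ such that $Y\cap K^{k_1}B^{T+3}y\subseteq P_j\setminus Z_j$ for all $y\in O$.}

If $j>k$ and $K^{k_1}B^{T+3}\subseteq B_j$, then this set avoids $Z_j$. Write one of its points as $v=gx_1$, with $g\in K^{k_1}$ and $x_1\in B^{T+3}y$. Let $u\in U_{6\kappa}\subseteq B^6$ satisfy $d(uv,v)<9$. Then $d(ux_1,x_1)<9$, since $N$ is normal. Lemma \ref{shorten}(ii), with $t=T+9$, gives $ux_1\in K^{\beta tk}U_\kappa x_1$. Hence
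\[
uv=(ugu^{-1})ux_1\in K^{\xi k_1+\beta tk}U_\kappa K^{k_1}v\subseteq U_\kappa K^jv
\]
when $j$ is large enough. This proves the claim.

Fix such a $j$, and let $L=L_j$. For $x\in O$, let $\cA(x)$ be the set of $z\in Y$ such that $d(x,z)\le T$ and some $j$-path avoiding $Z_j$ starts at $z$ and ends in $B^{T+3}x$. By Claim 2, $x\in\cA(x)$. By Corollary \ref{farwalls}(ii),
\begin{equation}\label{active}
\cA(x)\subseteq K^LB^{T+4}x.
\end{equation}
In particular, $\cA(x)$ is finite.

\emph{Claim 3. If $x,y$ are adjacent, $z\in\cA(x)$ and $d(y,z)\le T$, then $z\in\cA(y)$.}

Let $v\in B^{T+3}x$ be the end of a witnessing path. Since $d(v,z)\le1$, \eqref{lift} gives a point $u\in Nz\cap U_\kappa v$. Apply Claim 1 to $u$, and append to the path the images of $u_0,\dots,u_r$ under the retraction onto $Y$. These images are within $d$-distance $1$ of $z$, and they lie in $P_j\setminus Z_j$ by Claim 2. The result is a $j$-path avoiding $Z_j$ which ends in $B^{T+3}y$.

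Now color $X$ by Lemma \ref{coloring} for $w$ and $L$. By \eqref{active}, any two points of $\cA(x)$ are related by $K^LB^wK^L$. So two such points of the same color are at distance at most $1$. Let $\cM(x)\subseteq\cA(x)$ be given by Lemma \ref{local}. Define
\[
f(x,z)=\min\bigl(1,\max(0,4-d(x,z)/\rho)\bigr)\quad\text{for }x\in O,\ z\in\cM(x),
\]
and let $f$ vanish elsewhere. This weight covers $O$ and has order at most $c_n$. By \eqref{active}, its range lies in some $D^n_{m',k'}$ with $m'$ independent of $k$.

Finally, let $x,y$ be adjacent, and suppose that $f(x,z)>0$ or $f(y,z)>0$. Then $z$ is within $5\rho$ of both points. By Claim 3, the sets $\cA(x)$ and $\cA(y)$ agree within distance $T-5\rho$ of $z$. By \eqref{room}, $z$ lies in both $\cM(x)$ and $\cM(y)$. Thus $|f(x,z)-f(y,z)|\le d(x,y)/\rho\le\epsilon$.
\end{proof}

\section{Patching the scales}\label{patching}

All functions and relations in this section are on $Y$. Controlled functions are closed under finite maxima and under composition with nondecreasing unbounded maps $\N\to\N$. Also, if $\psi,\psi'$ are controlled, $m$ is fixed and $y\in D_{m,\psi(x)}x$, then $\psi'(y)$ is bounded in terms of $\max(\psi,\psi')(x)$.

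A reflexive symmetric Borel relation $R$ is \emph{$n$-tame} if there is a function $\lambda$, both controlled and $R$-controlled, such that for every $i$ there are $m$ and a controlled $\psi$ with
\begin{equation}\label{tame}
\lambda(x)\le i\ \text{ and }\ (x,y)\in R\quad\Longrightarrow\quad y\in D^n_{m,\psi(x)}x.
\end{equation}
So $\lambda$ bounds the rank of a move, and a second controlled function bounds its length. The remarks above and \eqref{products} show that \eqref{tame} remains true, with other $m$ and $\psi$, for chains of $R$-steps of any fixed length. In particular, if $R$ is $n$-tame, then $R^3\cup(B_{n+1}\cap G_{n+1})$ is $(n+1)$-tame.

\begin{lemma}\label{witness}
If $R$ is $n$-tame, then $\lambda$, and for each $i$ the pair $m,\psi$ in \eqref{tame}, can be chosen so that $\lambda(x)\le i$ also implies $x\in X_{m,\psi(x)}$.
\end{lemma}
\begin{proof}
Start with any $\lambda$ witnessing tameness. Let $\lambda'(x)$ be the least $i\ge\lambda(x)$ for which there is a chain $x=x_0,\dots,x_r$ in $Y$ with $r\le i$, $x_r\in X_{i,0}$, and every step in $R\cup B_i$. It is finite by Lemma \ref{stabilizers}. Adding a step at the start of a chain shows that $\lambda'$ is controlled and $R$-controlled. So it also witnesses tameness.

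On $\{\lambda'\le i\}$, the function $\lambda$ is uniformly bounded along these chains. Hence $x_r\in D_{m,\psi(x)}x$ for some $m\ge i$ and some controlled $\psi$. By Lemma \ref{stabilizers}, $x\in X_{m+2,4\psi(x)}$. Enlarging $m$ and $\psi$ gives both requirements.
\end{proof}

\begin{lemma}\label{cutoffs}
Let $R$ be symmetric, let $\lambda$ be $R$-controlled, and let $\epsilon>0$. There are Borel functions $\alpha_0,\alpha_1,\dots$ with values in $[0,1]$ such that
\begin{itemize}
\item[(i)] each $\alpha_i$ changes by at most $\epsilon$ along $R$;
\item[(ii)] at each point, at most four of them are positive and at least one equals $1$;
\item[(iii)] $\lambda$ is bounded on each $\{\alpha_i>0\}$, and each $\{\lambda\le k\}$ meets only finitely many of these sets.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $t_0<t_1<\cdots$ so that $\lambda\le t_{j+1}$ on the $R$-neighbors of $\{\lambda\le t_j\}$. Let $\iota(x)$ be the least $j$ with $\lambda(x)\le t_j$. This changes by at most $1$ along $R$. Take $\alpha_i=\min(1,\max(0,2-|\epsilon\iota-i|))$.
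\end{proof}

\begin{proposition}\label{step}
Let $R$ be $n$-tame and $\epsilon\in(0,1]$. There is an $(R,\epsilon)$-flat weight $f$ of order at most $16c_n$ which covers $Y$, and there is an $n$-tame relation $R'\supseteq R$ containing every pair $(x,z)$ with $f(x,z)>0$.
\end{proposition}
\begin{proof}
Take $\lambda$ from Lemma \ref{witness} and the functions $\alpha_i$ from Lemma \ref{cutoffs}. Let $Y_i$ be the set of $R$-neighbors of $\{\alpha_i>0\}$. Since $\lambda$ is bounded on $Y_i$, there are $m_i$ and a controlled $\psi_i\ge1$ such that every $x\in Y_i$ lies in $X_{m_i,\psi_i(x)}$ and has all its $R$-neighbors in $D^n_{m_i,\psi_i(x)}x$.

Let $m_i'$ and $\phi_i$ be given by Lemma \ref{localweight} for $n$, $m_i$ and $\epsilon$. We may assume that $\psi_i\ge\phi_i$. On $Y_i$, the function $\psi_i$ is controlled for the restriction of $R$. So Lemma \ref{cutoffs} gives functions $\alpha_{i,j}$ on $Y_i$.

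Let $Y_{i,j}$ be the set of $R$-neighbors in $Y_i$ of $\{\alpha_{i,j}>0\}$, and let $k_{i,j}\geq1$ bound $\psi_i$ on it. Lemma \ref{localweight}, with $k=k_{i,j}$, gives a weight $f_{i,j}$ of order at most $c_n$ which covers $Y_{i,j}$ and is flat on the $R$-pairs in $Y_{i,j}$. Its range lies in some $D^n_{m_i',k_{i,j}'}$. Put
\[
g_{i,j,z}(x)=\min\bigl(\alpha_i(x),\alpha_{i,j}(x),f_{i,j}(x,z)\bigr)
\]
on $Y_{i,j}$, and let $g_{i,j,z}$ vanish elsewhere.

If $g_{i,j,z}$ is positive at one end of an $R$-pair, then both ends lie in $Y_{i,j}$. So each $g_{i,j,z}$ changes by at most $\epsilon$ along $R$. At each point, at most $16c_n$ of these functions are positive and at least one equals $1$.

Call the nonempty sets $\{g_{i,j,z}>0\}$ \emph{pieces}. They are finite, because $f_{i,j}$ has range in a compact set. Let $f(x,z')$ be the maximum of $g_{i,j,z}(x)$ over the pieces whose least point is $z'$, or $0$ if there are none. Let $R'$ consist of $R$ and all pairs lying in a common piece. It remains to check that $R'$ is tame.

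A point of $\{\lambda\le i_0\}$ can lie only in pieces whose first index belongs to a finite set $I$, which depends only on $i_0$. The function $\lambda$ is bounded on $\bigcup_{i\in I}Y_i$, so it is $R'$-controlled. For such a point $x$, the second index $j$ is bounded in terms of $\max_{i\in I}\psi_i(x)$. A piece with indices $i,j$ containing $x$ lies in
\[
\bigl(D^n_{m_i',k_{i,j}'}\bigr)^{-1}D^n_{m_i',k_{i,j}'}\,x.
\]
Now \eqref{products} gives \eqref{tame} for $R'$.
\end{proof}

\section{Proof of the Main Theorems}\label{proofs}

\subsection*{Proof of Theorem \ref{unionthm}}
Let $G=\bigcup_nG_n$ be the given union. Choose increasing compact symmetric neighborhoods of the identity $S_n\subseteq G_n$ whose union is $G$. Let $\mu_n$ be a right Haar measure on $G_n$, and let $\delta_n(x,y)$ be the least $r$ with $y\in S_n^rx$, or $\infty$ if there is none. Polynomial growth gives an integer $q_n$ such that $\mu_n(S_n^{5r})\le q_n\mu_n(S_n^r)$ for infinitely many $r$. Let $\epsilon_n$ be as in Proposition \ref{union}, and put $t_0=1$.

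Given $t_n$, choose such an $r$ with $t_n\le2r\epsilon_n$. For $z$ in an $S_n^{2r}$-marker set for the action of $G_n$, put
\[
f_n(x,z)=\min\bigl(1,\max(0,2-\delta_n(x,z)/(2r))\bigr),
\]
and let $f_n$ vanish elsewhere. This weight covers $X$ and is $(S_n^{t_n},\epsilon_n)$-flat. By \eqref{pack}, it has order at most $q_n$. Put $t_{n+1}=t_n+8r$. Proposition \ref{union} now applies with $R_n=S_n^{t_n}$. \qed

\subsection*{Proof of Theorem \ref{mainthm}}
First suppose that $[G,G]$ is nilpotent. Then so is its closure, and Sections \ref{geometry}--\ref{patching} apply. Remove the invariant set discarded after Corollary \ref{farwalls}, on which $E$ is hypersmooth.

On the remaining part of $Y$, put $q_n=16c_n$. The relation $R_0=B_0\cap G_0$ is $0$-tame. Given an $n$-tame relation $R_n$, apply Proposition \ref{step} with $\epsilon=1/(3q_{n+1}+6)$ to get $f_n$ and $R_n'$. Put
\[
R_{n+1}=(R_n')^3\cup(B_{n+1}\cap G_{n+1}),
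\]
which is $(n+1)$-tame. The hypotheses of Proposition \ref{union} hold. Hence the restriction of $E$ to the whole marker set $Y$ is hypersmooth. It is also countable, so it is hyperfinite. The retraction onto $Y$ reduces $E$ to it.

In general, let $G'$ be a finite index subgroup with nilpotent commutator subgroup. This property is expressed by a group law, so it passes to the closure. We may therefore assume that $G'$ is closed, and hence open. Let $Y$ be a marker set for the action of $G'$. The restriction of the $G'$-orbit relation to $Y$ is hyperfinite by the first part. It has finite index in the restriction of $E$ to $Y$, which is thus hyperfinite as well. The retraction onto $Y$ is again the required reduction. \qed

\subsection*{Proof of Corollary \ref{linear}}
By the Lie--Kolchin--Mal'cev theorem \cite{We}, a virtually solvable linear group has a finite index subgroup which is triangularizable over the algebraic closure of the field. The commutator subgroup of this subgroup is nilpotent, so Theorem \ref{mainthm} applies. An amenable linear group which is finitely generated, or linear in characteristic zero, is virtually solvable by the Tits alternative \cite{T}. Conversely, every countable nonamenable group has a Borel action which is not hyperfinite \cite{JKL}. \qed

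\section{The Question for Solvable and Amenable Groups}

The natural conjecture is that Theorem \ref{mainthm} holds for every amenable lcsc group. This contains Weiss's question. We have not proved it, even for all solvable groups.

Commutativity of $G/N$ enters most seriously in Lemma \ref{stabilizers}. There, finitely many elements of a stabilizer approximately generate its image in $A_n$, and they can be transported along the orbit by conjugation. With one more solvable layer, the image of a stabilizer need not be finitely generated. New stabilizing elements of uncontrolled rank may then appear as one moves through an orbit, and we do not know how to obtain Lemma \ref{witness}.

\begin{thebibliography}{99}

\bibitem{BK} H. Becker and A. S. Kechris, \emph{The descriptive set theory of Polish group actions}, Cambridge University Press, 1996.

\bibitem{B} A. Bernshteyn, \emph{Distributed algorithms, the Lov\'asz Local Lemma, and descriptive combinatorics}, Invent. Math. 233 (2023).

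\bibitem{BY} A. Bernshteyn and J. Yu, \emph{Large-scale geometry of Borel graphs of polynomial growth}, arXiv:2302.04727.

\bibitem{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward and R. Tucker-Drob, \emph{Borel asymptotic dimension and hyperfinite equivalence relations}, Duke Math. J. 172 (2023).

\bibitem{C} M. R. Cotton, \emph{Abelian group actions and hypersmooth equivalence relations}, arXiv:1910.08621.

\bibitem{DG} L. Ding and S. Gao, \emph{Non-archimedean abelian Polish groups and their actions}, Adv. Math. 307 (2017).

\bibitem{DJK} R. Dougherty, S. Jackson and A. S. Kechris, \emph{The structure of hyperfinite Borel equivalence relations}, Trans. Amer. Math. Soc. 341 (1994).

\bibitem{GJ} S. Gao and S. Jackson, \emph{Countable abelian group actions and hyperfinite equivalence relations}, Invent. Math. 201 (2015).

\bibitem{GMRS} J. Greb\'ik, A. S. Marks, V. Rozho\v{n} and F. Shinko, \emph{Borel dimension growth and hyperfiniteness}, arXiv:2608.22565.

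\bibitem{JKL} S. Jackson, A. S. Kechris and A. Louveau, \emph{Countable Borel equivalence relations}, J. Math. Log. 2 (2002).

\bibitem{K} A. S. Kechris, \emph{Countable sections for locally compact group actions}, Ergodic Theory Dynam. Systems 12 (1992).

\bibitem{KST} A. S. Kechris, S. Solecki and S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. 141 (1999).

\bibitem{KMW} F. Kuhn, T. Moscibroda and R. Wattenhofer, \emph{On the locality of bounded growth}, Proceedings of PODC, 2005.

\bibitem{L} N. Linial, \emph{Locality in distributed graph algorithms}, SIAM J. Comput. 21 (1992).

\bibitem{MKS} W. Magnus, A. Karrass and D. Solitar, \emph{Combinatorial group theory}, Interscience, 1966.

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem{SS} S. Schneider and B. Seward, \emph{Locally nilpotent groups and hyperfinite equivalence relations}, arXiv:1308.5853.

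\bibitem{T} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

\bibitem{We} B. A. F. Wehrfritz, \emph{Infinite linear groups}, Springer, 1973.

\bibitem{W} B. Weiss, \emph{Measurable dynamics}, Contemp. Math. 26 (1984).

\bibitem{ZW} J. Zhu and Y. Wu, \emph{Asymptotic property C of the wreath product $\Z\wr\Z$}, arXiv:1607.07599.

\end{thebibliography}

\end{document}
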